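# Token swapping is hard to approximate on trees, and the factor 4 is optimal on graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

Aichholzer et al. proved that token swapping is NP-hard on trees. We prove that it has no polynomial-time approximation scheme on trees unless P = NP. Specifically, it is NP-hard to approximate within $12/11-\varepsilon$, and within $4/3-\varepsilon$ assuming the Unique Games Conjecture. Both bounds hold on subdivided stars of bounded radius and on trees of maximum degree 3. On general graphs we prove, unconditionally, that approximation within $4-\varepsilon$ is NP-hard. This matches the known 4-approximation and improves the previous bound of $14/13-\varepsilon$.

## 1. Introduction

An instance of *token swapping* is a connected graph with one token on each vertex. Each token has a target vertex, and the targets are distinct. A *swap* exchanges the tokens at the ends of an edge. We write OPT for the least number of swaps that brings every token to its target.

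### Previous results

**Trees.** Three 2-approximation algorithms are known [2, 14, 16]. Aichholzer et al. [1] proved that computing OPT is NP-hard. They also showed that a broad class of algorithms cannot beat the factor 2. Their reduction gives no constant approximation gap, and its trees have unbounded degree and unbounded diameter and are not subdivided stars. To our knowledge, a polynomial-time approximation scheme for trees had not been ruled out. Exact hardness at bounded diameter was known for graphs of treewidth 2 [6].

**General graphs.** Miltzow et al. [11] gave a 4-approximation and proved APX-hardness. The best previous hardness factor is $14/13-\varepsilon$, due to Hiken and Wein [10]. Whether 4 is optimal is posed as an open problem in [1].

### New results

"NP-hard to approximate within $\rho$" means that distinguishing $\mathrm{OPT}\le K$ from $\mathrm{OPT}>\rho K$ is NP-hard under deterministic reductions.

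**Theorem 1 (trees).** For every $\varepsilon>0$, token swapping on trees is NP-hard to approximate

- (a) within $12/11-\varepsilon$, unconditionally;
- (b) within $4/3-\varepsilon$, if the Unique Games Conjecture holds.

Both statements hold for subdivided stars whose radius is bounded in terms of $\varepsilon$. Both also hold for trees of maximum degree 3.

**Theorem 2 (graphs).** For every $\varepsilon>0$, token swapping is NP-hard to approximate within $4-\varepsilon$, even on graphs whose maximum degree is bounded in terms of $\varepsilon$.

Theorem 1 strengthens the main theorem of [1] from exact hardness to constant-factor hardness, on more restricted trees. Part (a) already exceeds the best previous bound for general graphs. Theorem 2 determines the approximation threshold on general graphs. We do not determine the threshold on trees, where the best upper bound remains 2.

A proof of the Unique Games Conjecture has been announced [12]. Granting it, Theorem 1(b) is unconditional. Nothing else here depends on that announcement.

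### Sources of ideas

Our trees generalize an example of Biniaz et al. [5], in which spare leaves help to permute the contents of several long branches cyclically. We replace the cycle by an arbitrary regular digraph and bound OPT on both sides in terms of its maximum acyclic subgraph.

The proof of Theorem 2 uses the observation that opposing tokens can share swaps on a long path, as in [10, 15]. Encoding labels by paths appears in [10]. Choosing routes at random, so that short unintended paths are rare, follows Andrews's work on network design [3].

## 2. Three standard facts

The *displacement* of a rearrangement is the sum, over all tokens, of the distance between the old and the new position. The following facts are known [1, 10, 11].

**Lemma 3.**

- (a) Two tokens at distance $\ell\ge1$ can be exchanged with $2\ell-1$ swaps, with no net effect on other tokens.
- (b) A rearrangement of displacement $D$ can be carried out with at most $2D$ swaps.
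- (c) In a shortest solution, no two tokens swap with each other twice.

*Proof.* (a) Carry one token along a shortest path, then carry the other back.

(b) A cycle $(v_1\,v_2\cdots v_r)$ is a product of the transpositions $(v_i\,v_{i+1})$, $i<r$. Apply (a) to each.

(c) Delete both swaps from the sequence of edges. The two tokens exchange roles in between, and the final configuration is unchanged. ∎

## 3. Trees

Digraphs may have parallel arcs but no loops. A digraph is *$d$-regular* if every in-degree and out-degree equals $d$. Let $\mu(H)$ be the largest fraction of the arcs of $H$ that point forward in a linear order of its vertices. Comparing an order with its reverse shows that $\mu(H)\ge1/2$.

### 3.1 Construction

Let $H$ be $d$-regular with $n$ vertices, and let $k$ be a positive multiple of $3d$. By König's edge-colouring theorem, the arcs of $H$ split into $d$ permutations $\sigma_1,\dots,\sigma_d$ of its vertices. These have no fixed points. Extend the sequence by $\sigma_{j+d}=\sigma_j$.

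Take any tree with $nk$ vertices, called the *core*, and let $h$ be its diameter. For each vertex $v$ of $H$ add a path $v_1\cdots v_k$, called *leg $v$*, and join $v_1$ to a core vertex. The vertex $v_j$ has *depth* $j$, and vertices of greater depth in the same leg are *below* it.

For $j>k/3$, the token starting at $u_j$ has target $v_j$, where $v=\sigma_j(u)$. We call it a *traveller of level $j$ from $u$ to $v$*. Every other token has its starting vertex as its target. The travellers in any $d$ consecutive levels correspond bijectively to the arcs of $H$.

**Proposition 4.** With $\mu=\mu(H)$,
$$
\frac{n(k-d-2)^2}{1+\mu}\;\le\;\mathrm{OPT}\;\le\;nk^2\Big(\frac12+\frac49(1-\mu)\Big)+nk(d+6h).
$$

### 3.2 Proof of the lower bound

Fix any solution, with $T$ swaps. *Time $t$* refers to the configuration after $t$ swaps.

Let $e$ be a traveller from $u$ to $v$. Let $a_e$ be the index of the first swap taking $e$ out of leg $u$, and $b_e$ the index of the last swap taking it into leg $v$. Then $a_e<b_e$, and $e$ is in the core at times $a_e$ and $b_e-1$.

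Call $e$ *active* at time $t$ if $t<a_e$ or $t\ge b_e$. In the first case it is in leg $u$, and in the second it is in leg $v$. A token is *$j$-heavy* at time $t$ if it is an active traveller of level at least $j$. Let $N_v(j,t)$ be the number of $j$-heavy tokens in leg $v$ at time $t$.

A swap inside a leg does not change which tokens are active. If such a swap involves an active traveller, *charge* it to one active participant of maximum level. In particular, if an active traveller of level $j$ swaps inside a leg with a token that is not $j$-heavy, that traveller is charged.

**Claim.** A traveller $e$ of level $j$ from $u$ to $v$ is charged at least $k-N_u(j,a_e-1)$ times before swap $a_e$, and at least $k-N_v(j,b_e)$ times after swap $b_e$.

*Proof.* While $e$ stays in one leg, a token can join or leave the set of tokens below $e$ only by swapping with $e$.

At time $t=a_e-1$, the token $e$ is at $u_1$. Let $f$ be one of the $k-N_u(j,t)$ tokens in leg $u$ that are not $j$-heavy. Then $f$ is below $e$. Define a time $t_0\le t$ as follows.

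- If $f$ is a traveller of level at least $j$, then $a_f\le t<b_f$. Put $t_0=a_f$. At that time $f$ is in the core.
- Otherwise put $t_0=0$. At that time every token below $e$ is a traveller of level greater than $j$.

In both cases $f$ is not below $e$ at time $t_0$, and $f$ is never $j$-heavy during $[t_0,t]$. So $e$ and $f$ swap inside leg $u$ during this interval, and $e$ is charged. Different tokens $f$ give different swaps.

The second assertion is the same argument with time reversed. Start at time $b_e$, when $e$ is at $v_1$, and use $b_f-1$ and $T$ in place of $a_f$ and $0$. ∎

Put $M_v(j)=\max_tN_v(j,t)\le k$. At each level, one traveller starts in each leg and one ends there. The claim therefore gives
$$
T\ge2\sum_{k/3<j\le k}\ \sum_v\big(k-M_v(j)\big). \tag{1}
$$

Fix $j$ and put $\ell=k-j+1$. For each $v$, choose a time $\theta_v$ with $N_v(j,\theta_v)=M_v(j)$. Order the vertices of $H$ by $\theta_v$, breaking ties arbitrarily.

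There are $n\ell$ travellers of level at least $j$. Such a traveller $e$, from $u$ to $v$, can be counted in $\sum_wN_w(j,\theta_w)$ only in the terms $w=u$ and $w=v$. If it is counted in both, then
$$\theta_u<a_e<b_e\le\theta_v,$$
so its arc points forward. The number of these travellers with forward arcs is at most $\mu nd\lceil\ell/d\rceil\le n(\mu\ell+d)$. Hence
$$
\sum_vM_v(j)\le n\big((1+\mu)\ell+d\big).
$$

Write $x_+=\max(x,0)$. The inner sum in (1) is nonnegative, so it is at least $n\,(k-d-(1+\mu)\ell)_+$. In (1), $\ell$ ranges from $1$ to $2k/3$. The last expression vanishes for larger $\ell$, because $\mu\ge1/2$. Therefore
$$
T\ge2n\int_1^\infty\big(k-d-(1+\mu)x\big)_+\,dx=\frac{n(k-d-1-\mu)^2}{1+\mu}\ge\frac{n(k-d-2)^2}{1+\mu}.
$$
This proves the lower bound. ∎

### 3.3 Proof of the upper bound

Suppose a token $f$ is in the core, or in leg $v$ at depth at most $j$. To *insert $f$ at $v_j$*, first exchange it with the token at $v_1$ if it is in the core, using Lemma 3(a). Then swap it down to $v_j$.

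An insertion costs at most $j+2h$ swaps. It does not affect other legs or the vertices below $v_j$. If $f$ came from the core, the token at $v_1$ goes to the core and the tokens at $v_2,\dots,v_j$ move up one place.

Fix an order of $H$ attaining $\mu$. Call each traveller *forward* or *backward* according to its arc. Call the $nk$ tokens that start in the core *spares*.

**Phase 1.** Process the legs in the fixed order. Suppose $p$ backward travellers have targets in leg $v$. Form a list $\Lambda_v$ of $k$ tokens. It begins with $p$ spares currently in the core. These are followed, in order of target depth, by the $k-p$ tokens that have targets in leg $v$ and are not backward travellers. For $j=k,\dots,1$, insert the $j$-th entry of $\Lambda_v$ at $v_j$.

To see that this is possible, note that when we reach $v$, each earlier leg $u$ holds exactly $\Lambda_u$ and all other legs are untouched. So at least $k$ spares are in the core. Every forward traveller to $v$ is in the core too, and the non-travellers with targets in leg $v$ are still in that leg.

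This phase costs at most $nk(k+1)/2+2hnk$.

**Phase 2.** For each leg $v$ and for $j=k,\dots,1$, do the following. If the token with target $v_j$ is a backward traveller, insert it at $v_j$ from the core.

The following invariant holds before depth $j$ is treated:

- All vertices below $v_j$ hold their correct tokens.
- The vertices $v_1,\dots,v_j$ hold one spare for each backward traveller with a target among them, followed in the correct order by the other tokens with targets among them.

If the token with target $v_j$ is not a backward traveller, it is already in place. Otherwise $v_1$ holds a spare, which the insertion ejects. In both cases the invariant is preserved, so all legs end up correct.

For $k/(3d)<i\le k/d$, the levels $(i-1)d+1,\dots,id$ contain exactly $(1-\mu)nd$ backward travellers. This phase therefore costs at most
$$
(1-\mu)nd\sum_{k/(3d)<i\le k/d}id+2hnk=(1-\mu)\,n\Big(\frac{4k^2}{9}+\frac{kd}{3}\Big)+2hnk.
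$$

**Phase 3.** The core now holds exactly the spares. By Lemma 3(b), at most $2hnk$ swaps return them to their targets.

Adding the three costs completes the proof of Proposition 4. ∎

### 3.4 Hard regular digraphs

We use the known hardness of Maximum Acyclic Subgraph.

**Theorem A.** For every $\eta>0$, it is NP-hard to distinguish digraphs with $\mu\ge\kappa-\eta$ from digraphs with $\mu\le1/2+\eta$, where

- $\kappa=3/4$ unconditionally (Bhangale and Khot [4]; this is the gap behind their factor $2/3$);
- $\kappa=1$ under the Unique Games Conjecture (Guruswami, Manokaran and Raghavendra [9]).

Arc weights in these results can be replaced by parallel arcs after rounding, with an arbitrarily small change in $\mu$.

We also use standard explicit expanders, obtained for example as powers of the graphs in [7, Section 2] with loops added. For every $\lambda>0$ there is an integer $c$ with the following property. For each $N\ge1$, one can construct in polynomial time a symmetric nonnegative integer $N\times N$ matrix $A$, with row sums $c$, such that $\|Ax\|_2\le\lambda c\|x\|_2$ whenever $x\perp\mathbf 1$.

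The next lemma is a version of the usual expander replacement.

**Lemma 5.** For every $\eta\in(0,1/2)$ there are an integer $d$ and a polynomial-time map from digraphs $H$ to $d$-regular digraphs $H'$ such that:

- $\mu(H')\ge\mu(H)-2\eta$;
- if $\mu(H)\le1/2+\eta$, then $\mu(H')\le1/2+4\eta$.

*Proof.* **Balancing.** Let $H$ have $m$ arcs. Let $U$ be the set of vertices whose out-degree exceeds their in-degree, and let $B$ be the total excess. Place $U$ before its complement, and order each part so that at least half of its internal arcs point forward. This gives at least $(m+B)/2$ forward arcs.

If $B>2\eta m$, then $\mu(H)>1/2+\eta$, and we let $H_1$ be a directed cycle of length $\lceil1/\eta\rceil$. Otherwise obtain $H_1$ by adding $B$ arcs to balance all vertices and deleting isolated vertices. This changes $\mu$ by at most $2\eta$. In both cases it suffices to construct a regular $H'$ with
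$$\mu(H_1)\le\mu(H')\le\mu(H_1)+\eta.$$

**Equalizing degrees.** Put $t=\lceil6/\eta\rceil$ and $\lambda=t^{-2}$. Replace each vertex $u$ of $H_1$, of in- and out-degree $N_u$, by a set $V_u$ of $N_u$ points with an expander matrix $A_u$. Assign the out-arcs of $u$ bijectively to $V_u$, and likewise the in-arcs.

Suppose an arc $(u,v)$ is assigned to $i\in V_u$ and $j\in V_v$. Replace it by $A_u(i,i')A_v(j,j')$ arcs from $i'$ to $j'$, for all $i'\in V_u$ and $j'\in V_v$. The resulting digraph $H'$ is $c^2$-regular. Keeping each $V_u$ consecutive shows that $\mu(H')\ge\mu(H_1)$.

Conversely, fix an order $\prec$ of $H'$. Let $X_u$ be uniform on $V_u$. For $i\in V_u$, let $Y_i$ have distribution $A_u(i,\cdot)/c$. Take all these variables independent, and put
$$
\delta_i=\max_W\big|\Pr[Y_i\in W]-\Pr[X_u\in W]\big|,
$$
where $W$ ranges over the initial segments of $(V_u,\prec)$.

For a fixed $W$, the absolute difference has average at most $\lambda$ over $i\in V_u$, by the spectral bound and Cauchy–Schwarz. Consider the segments of sizes $\lfloor sN_u/t\rfloor$ for $0\le s\le t$. If $N_u\le t$, these are all the initial segments. Otherwise every initial segment lies between two of them whose sizes differ by at most $2N_u/t$. Thus the average of $\delta_i$ over $V_u$ is at most $t\lambda+2/t=3/t$.

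Among the arcs replacing $(u,v)$, the forward fraction is
$$
\Pr[Y_i\prec Y_j]\le\Pr[X_u\prec Y_j]+\delta_i\le\Pr[X_u\prec X_v]+\delta_i+\delta_j.
$$
Average this over the arcs of $H_1$. The points $X_u$ induce an order of $H_1$, so the first term on the right averages to at most $\mu(H_1)$. Every point occurs once as $i$ and once as $j$. Hence $\mu(H')\le\mu(H_1)+6/t\le\mu(H_1)+\eta$. ∎

### 3.5 Proof of Theorem 1

Apply Lemma 5 to an instance from Theorem A, and then apply the construction of Section 3.1. Choose $k$ so that $d+2+6h\le\eta k$, using either of the following cores.

- **A star, with all legs attached to its centre.** Here $h=2$, so $k$ can be a constant depending only on $\eta$. The tree is a subdivided star of radius $k$.
- **A balanced binary tree in heap shape, with the legs attached to distinct leaves.** It has at least $nk/2\ge n$ leaves, and $h\le2\log_2(nk)$. So $k=O_\eta(\log n)$ suffices, and the maximum degree is 3.

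By Proposition 4, the two cases of Theorem A give, respectively,
$$
\frac{\mathrm{OPT}}{nk^2}\le\frac12+\frac49(1-\kappa+3\eta)+\eta
\qquad\text{and}\qquad
\frac{\mathrm{OPT}}{nk^2}\ge\frac{(1-\eta)^2}{3/2+4\eta}.
$$
As $\eta\to0$, the ratio of these bounds tends to
$$\frac{2/3}{1/2+4(1-\kappa)/9}.$$
This equals $12/11$ for $\kappa=3/4$ and $4/3$ for $\kappa=1$. ∎

## 4. General graphs

Notation in this section is independent of Section 3.

The reduction rests on a difference in the cost of crossing a path of length $L$. If many tokens cross it, about equally often in each direction, the cost is about $L/2$ per token. If only one token needs to cross it, the cost is about $2L$, because some other token must cross in the opposite direction.

A *Label Cover* instance consists of a bipartite graph $(X,Y,E)$, alphabets $\Sigma$ and $\Sigma'$, and maps $\pi_{xy}:\Sigma\to\Sigma'$ for $xy\in E$. A labelling assigns elements of $\Sigma$ to $X$ and elements of $\Sigma'$ to $Y$. It *satisfies* $xy$ if $\pi_{xy}$ maps the label of $x$ to the label of $y$. We write $\Gamma(\cdot)$ for neighbourhoods in this graph.

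**Theorem B** (the PCP theorem and Raz [13], in the regular form of Feige [8]). For every $\delta>0$ there are constants $a,b,|\Sigma|,|\Sigma'|$ for which the following is NP-hard. Given an instance with all degrees in $X$ equal to $a$ and all degrees in $Y$ equal to $b$, distinguish between:

- YES: some labelling satisfies every edge;
- NO: every labelling satisfies at most a $\delta$ fraction of the edges.

### 4.1 Construction

Fix an integer $L\ge8$ and take an instance from Theorem B with $\delta=L^{-3}$. Put
$$
q=2L^2+2,\qquad M=\lceil2L^3(1+\ln|\Sigma|)\rceil,\qquad m=aM,\qquad g=4mL^2.
$$
Let $n$ be a sufficiently large multiple of $L^2$, and put $w=bn/L^2$. All these parameters depend only on $L$. Fix a linear order on $Y\times[M]$.

**Terminals.** An *agent* is a pair $\tau=(x,c)\in X\times[n]$. It has a *terminal* vertex $s_{\tau,i}$ for each $i\in\mathbb Z_q$. The token at $s_{\tau,i}$, called *traveller $(\tau,i)$*, has target $s_{\tau,i+1}$. Every other token has its starting vertex as its target.

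**Pipes.** For each $(i,y,r,\beta,z)\in\mathbb Z_q\times Y\times[M]\times\Sigma'\times[w]$, create a path with $L$ edges, called a *pipe*. The pipes are vertex-disjoint.

**Routes.** For each agent $\tau=(x,c)$, each $i\in\mathbb Z_q$ and each $\sigma\in\Sigma$, create a *route* $(\tau,i,\sigma)$. It has $m$ *steps*, indexed by the pairs $(y,r)\in\Gamma(x)\times[M]$ in the fixed order. Step $(y,r)$ chooses one of the $w$ pipes $(i,y,r,\pi_{xy}(\sigma),z)$ and a direction along it. These choices are fixed in Lemma 6.

The route has its own new vertices $t_0,\dots,t_m$, called *stations*. Join $s_{\tau,i}$ to $t_0$, and $t_m$ to $s_{\tau,i+1}$. For the $j$-th step, join $t_{j-1}$ to the entry end of its pipe and $t_j$ to the exit end. These two edges are the *links* of the step. Every station has degree 2.

If the graph is disconnected, join its components in a chain by bridges at terminals or pipe ends. A simple path between two vertices of one original component uses none of these bridges. The final graph has polynomial size, and its maximum degree is bounded in terms of $L$.

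Let $N=q|X|n$ be the number of travellers, and put
$$S=Mbn,\qquad I=Nm=q|Y|S.$$

### 4.2 Fixing the choices

A *site* is a pair $(i,y)\in\mathbb Z_q\times Y$. A *local labelling* at this site is a map $\lambda:\Gamma(y)\times[n]\to\Sigma$. It selects the $S$ steps with indices $(y,r)$, $r\in[M]$, on the routes $(\tau,i,\lambda(\tau))$. Let $p_\beta$ be the fraction of these $bn$ agents $\tau=(x,c)$ for which $\pi_{xy}(\lambda(\tau))=\beta$.

The *imbalance* of a pipe is the absolute difference between the numbers of selected steps using it in the two directions. The site is *good* if every local labelling satisfies both of the following.

- **(A)** The selected steps use at least $S\big(1-L^2\sum_\beta p_\beta^2-1/L\big)$ distinct pipes.
- **(B)** If some $p_\beta$ equals 1, the imbalances sum to at most $2S/L$.

Let $J$ be the bipartite multigraph whose nodes are the agents and the pipes. It has one edge for every step of every route, joining the agent of the route to the pipe of the step. An agent is *good* if the nodes within distance $g$ of it induce a tree in $J$. Two parallel edges count as a cycle.

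**Lemma 6.** For a large enough constant $n$, one can find in deterministic polynomial time choices for which at most a $1/L$ fraction of the sites, and at most a $1/L$ fraction of the agents, are not good.

*Proof.* First make all choices independently and uniformly at random.

**Sites.** Fix a site and a local labelling. The expected number of pairs of selected steps that share a pipe is at most
$$M\sum_\beta\frac{(p_\beta bn)^2}{w}=SL^2\sum_\beta p_\beta^2.$$
The number of distinct pipes used is at least $S$ minus the number of such pairs.

If some $p_\beta=1$, only $Mw$ pipes can be used. The signed imbalance of each has mean 0 and variance $bn/w=L^2$. So the expected total imbalance is at most $MwL=S/L$.

Changing the choice of one step changes the number of pipes used, and the total imbalance, by at most 2. By McDiarmid's bounded-differences inequality, each of (A) and (B) fails with probability at most $\exp(-S/(2L^2))$. There are $|\Sigma|^{bn}$ local labellings. By the choice of $M$, the site fails to be good with probability at most $2e^{-bn}$.

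**Agents.** Suppose $\tau$ is not good. A breadth-first tree and one further edge give a walk from $\tau$ with $\ell\le2g+1$ distinct edges, whose nodes are distinct except that the last repeats an earlier one.

Define the *type* of an agent, pipe or step by forgetting its copy index $c$ or $z$. Each node type is incident with a number of step types that is bounded independently of $n$ and of the instance size. So there are $O_L(1)$ possibilities for $\ell$, the types along the walk, and the position of the repetition.

There are $O_L(n^{\ell-1})$ choices of copy indices for the $\ell-1$ nodes other than $\tau$. These data prescribe the pipes of $\ell$ distinct steps, an event of probability at most $w^{-\ell}$. Hence $\tau$ fails to be good with probability $O_L(1/n)$.

**Derandomization.** Let $Z$ be the fraction of sites that are not good plus the fraction of agents that are not good. Fix the constant $n$ so that $\mathbb E Z\le1/L$.

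Whether a site is good depends on a constant number of choices. Whether $(x,c)$ is good depends only on the steps of agents $(x',c')$ with $x'$ within distance $g$ of $x$ in the Label Cover graph. This is again a constant number of choices. Conditional expectations of $Z$ can therefore be computed in polynomial time by enumeration. Fix the choices one at a time without increasing the conditional expectation. ∎

### 4.3 The YES case

**Lemma 7.** In the YES case, $\mathrm{OPT}\le(L/2+C)I$ for an absolute constant $C$.

*Proof.* All constants hidden by $O(\cdot)$ in this proof are absolute.

Take a labelling that satisfies every edge. Give traveller $((x,c),i)$ the route determined by the label of $x$. At every site, some $p_\beta$ equals 1. So at most $q|Y|Mw=I/L^2$ pipes are used. By (B) and Lemma 6, their total imbalance is at most $2I/L+I/L=3I/L$.

First swap each traveller onto the first station of its route. Then process the used pipes in the order of their indices $(y,r)$, breaking ties arbitrarily.

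Consider a pipe used by $f^+$ travellers from left to right and $f^-$ from right to left. By symmetry assume $\Delta=f^+-f^-\ge0$. Processing the pipe will have exactly the following net effect.

- Each of these travellers advances from its station before the pipe to its station after the pipe.
- The tokens on the latter stations move to the vacated stations. All but $\Delta$ of them go to a station adjacent to the same end of the pipe as their old station.
- No other token changes position.

The second requirement can be met. There are $f^-$ displaced tokens and $f^+$ vacated stations on the left, and $f^+$ displaced tokens and $f^-$ vacated stations on the right. By induction, when a pipe is processed, its travellers are at the stations just before it, and the stations just after it hold their original tokens.

To obtain this effect, take $f^-$ of the stations with waiting travellers on the left, $A_1,\dots,A_{f^-}$, and all those on the right, $B_1,\dots,B_{f^-}$. For each $j$ in turn, carry the traveller at $A_j$ through the pipe to $B_j$. This takes $(L+2)f^-$ swaps in total.

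The travellers from the $B_j$ and the $L+1$ original pipe tokens now occupy the stations $A_j$ and the pipe. So every token is within distance 2 of the position required above, with the possible exception of:

- at most $L+1$ travellers inside the pipe;
- the $L+1$ original pipe tokens;
- $\Delta$ unpaired travellers and $\Delta$ station tokens.

Each exception is within distance $L+2$ of its required position. The remaining displacement is thus at most $4(f^++f^-)+(L+2)(2L+2+2\Delta)$. Finish by Lemma 3(b). The cost of processing the pipe is at most
$$
\tfrac L2(f^++f^-)+O\big(f^++f^-+L^2+L\Delta\big).
$$
Over all used pipes, $f^++f^-$ sums to $I$. The total cost is therefore at most $LI/2+O(I)$.

After the last pipe, each traveller is adjacent to its target. So is the token displaced from its first station. The other $I$ displaced station tokens are within distance 2 of their targets, except for at most $3I/L$ that are within distance $L+2$. The remaining displacement is $O(I)$, and Lemma 3(b) completes the solution. ∎

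### 4.4 The NO case

Fix a shortest solution. The *net flow* of a token on an oriented edge is the number of its forward crossings minus the number of its backward crossings.

An internal vertex of a pipe has degree 2, and it is the start of a token exactly when it is that token's target. Hence each token has the same net flow on all edges of a pipe. Call a pipe *crossed* if some token has nonzero net flow on it.

**Lemma 8.** At least $2L-1$ swaps take place on each crossed pipe.

*Proof.* The net flows of all tokens on an edge sum to zero. So at least two tokens have nonzero net flow on the pipe, and each of them traverses all $L$ of its edges. By Lemma 3(c), they share at most one swap. ∎

**Lemma 9.** Suppose $\tau$ is good and traveller $(\tau,i)$ takes part in at most $g$ swaps. Then for some $\sigma$, all but at most $2L^2$ of the pipes on route $(\tau,i,\sigma)$ are crossed.

*Proof.* The traveller's net flow is a unit flow from $s_{\tau,i}$ to $s_{\tau,i+1}$. Its support contains a simple path $P$ between these terminals, with at most $g$ edges. Every pipe contained in $P$ is crossed.

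Map each pipe vertex to its pipe, and each terminal or station to its agent. Then $P$ becomes a closed walk in $J$ from $\tau$, of length at most $g$. Since $\tau$ is good, this walk lies in a tree, so it uses each edge of $J$ an even number of times. An edge of $J$ corresponds to the two links of one step, and $P$ is simple. Thus $P$ contains both links of a step or neither.

Stations have degree 2 and are not endpoints of $P$. It follows that, for each route, $P$ contains all the edges at its stations or none of them. In the first case say that $P$ *follows* the route. The path $P$ follows at most $g/(2m)=2L^2$ routes.

Let $k_j$ be the number of routes $(\tau,j,\cdot)$ that $P$ follows. The degree of $s_{\tau,j}$ in $P$ is $k_{j-1}+k_j$, and this is odd exactly for $j\in\{i,i+1\}$. If $k_i=0$, then all other $k_j$ are odd, so $P$ follows at least $q-1>2L^2$ routes. This is impossible. Hence $P$ follows some route $R=(\tau,i,\sigma)$.

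Any other followed route shares at most one pipe with $R$. Otherwise the image of $P$ in $J$ would contain parallel edges or a 4-cycle. So all but at most $2L^2$ pipes of $R$ lie on no other followed route. At each end of such a pipe, $P$ contains exactly one link. Therefore $P$ continues into the pipe and contains all of it. ∎

**Lemma 10.** In the NO case, $\mathrm{OPT}\ge(2L-15)I$.

*Proof.* We may assume $\mathrm{OPT}\le2LI$. Each swap involves two tokens, so at most $4LI/g=N/L$ travellers take part in more than $g$ swaps. At most $N/L$ travellers belong to agents that are not good. Give each of these at most $2N/L$ exceptional travellers an arbitrary label. Give every other traveller the label supplied by Lemma 9.

These labels select one route for each traveller and a local labelling at each site. Write $p_\beta(i,y)$ for the resulting fractions.

Fix $i$, and label the Label Cover instance at random as follows. Give $x$ the label of traveller $((x,c),i)$ for a uniform $c\in[n]$. Independently, give $y$ the label $\beta$ with probability $p_\beta(i,y)$. All vertices of $Y$ have the same degree, so the expected fraction of satisfied edges is
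$$
\frac1{|Y|}\sum_y\sum_\beta p_\beta(i,y)^2.
$$
In the NO case this is at most $\delta=L^{-3}$.

Different sites use different pipes. Summing (A) over the good sites shows that the number of distinct pipes on the selected routes is at least
$$I\big(1-1/L-L^2\delta-1/L\big)=I(1-3/L).$$

By Lemma 9, the number of these pipes that are not crossed is at most $(2N/L)m+2L^2N$. This is at most $4I/L$, since $m\ge L^3$. Lemma 8 now gives
$$
\mathrm{OPT}\ge(2L-1)(1-7/L)I\ge(2L-15)I,
$$
as required. ∎

### 4.5 Proof of Theorem 2

For fixed $L$, the construction runs in deterministic polynomial time by Lemma 6, and it produces a connected graph of bounded degree. By Theorem B and Lemmas 7 and 10, it is NP-hard to distinguish
$$\mathrm{OPT}\le(L/2+C)I\qquad\text{from}\qquad\mathrm{OPT}\ge(2L-15)I.$$
The ratio of these bounds tends to 4 as $L\to\infty$. ∎
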